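# Quadratic Diophantine Equations over the Natural Numbers Are in NP

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hilbert's tenth problem is decidable in degree two and undecidable in degree four. Over the natural numbers, the complexity of the degree-two case has been known only for two unknowns. We show that it is NP-complete for any number of unknowns, and that it stays in NP when arbitrary linear inequalities are added.

Least solutions can have exponentially many digits, so our certificates need not contain one. Instead, they establish the existence of an affine loop that preserves the equation and eventually enters the feasible region. We also use cubic analogues of these loops to show that, in degree three, no elementary function bounds the least natural solution.

## 1 Introduction

A quadratic equation with linear side conditions is the simplest non-linear constraint on integer variables. It appears as soon as an integer program or a Presburger formula contains a single product. Two is also the highest degree for which Hilbert's tenth problem is known to be decidable: degree four is undecidable [16], and degree three is open.

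**Quadratic Equations.** Siegel [19] decided whether a quadratic equation has an integer solution. The version over $\mathbb N$ was decided only in 2004, by Grunewald and Segal [9], without a complexity bound. It is NP-hard even for two unknowns [15].

Membership in NP cannot be proved by guessing a solution, because the least natural solution of $x^2-5^{2k+1}y^2=-1$ has exponentially many digits. Lagarias [14] nevertheless placed the problem for two unknowns in NP. To our knowledge, no complexity bound was known for the general problem.

**Loops as Certificates.** Hitarth, Kenison, Kovács and Varonka [10] synthesise loops with a prescribed quadratic invariant. They restrict the quadratic form to a plane and iterate an automorphism of infinite order, obtained from Pell's equation. One solution thus generates infinitely many.

We apply this idea over the integers and choose the plane so that the expanding direction of the loop points into the feasible region. The loop then carries a solution that violates the inequalities to one that satisfies them. A verifier only has to check that such a loop exists, and never has to run it.

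**Our Contributions.**

1. Deciding whether a quadratic equation has an integer solution in a given rational polyhedron is NP-complete (Theorem 5.6). The dimension is part of the input, and the quadratic form may be singular.
2. There are solvable cubic equations over $\mathbb N$, of size polynomial in $k$, whose least solution is at least a tower of exponentials of height $k$ (Theorem 6.1).

**Paper Outline.** Section 2 fixes notation. Section 3 deals with equations without inequalities, and Section 4 constructs the loops. Section 5 assembles the certificates, and Section 6 treats cubic equations. Section 7 discusses related work and consequences.

## 2 Preliminaries

### 2.1 Quadratic polynomials

We write a quadratic polynomial in $n$ variables as $f=Q+L+c$, where $Q$ is a quadratic form and $L$ is a linear form. After doubling $f$, we may assume that $Q(x)=x^{\mathsf T}A_Qx$ for a symmetric integer matrix $A_Q$. Put
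$$B(x,y)=x^{\mathsf T}A_Qy,\qquad \delta=\det A_Q,\qquad \operatorname{rad}Q=\ker A_Q .$$
The norm $\|\cdot\|$ of a vector or linear form is the largest absolute value of an entry. Inequalities between vectors are entrywise, and $v>0$ means that all entries are positive.

**Definition 2.1.** The form $Q$ is *irreducible* if it is not a product of two rational linear forms. It *changes sign* if $Q(v_+)>0>Q(v_-)$ for some $v_+,v_-\in\mathbb N^n$. It is *Lorentzian* if its signature is $(1,n-1)$.

For a Lorentzian form, the set $\{Q>0\}$ consists of two opposite convex cones, which we call its *sides*. If $y$ lies on one side and $v\ne0$ lies in the closure of the same side, then $B(y,v)>0$.

When $\delta\neq0$, put $D=2|\delta|$, define $h\in\mathbb Z^n$ by $2B(h,\cdot)=D\,L$, and put $\tau=Q(h)-D^2c$. Then
$$Q(Dx+h)=D^2f(x)+\tau. \tag{1}$$
Integer zeros of $f$ thus correspond to integer solutions of $Q(y)=\tau$ with $y\equiv h\pmod D$. Replacing $f$ by $-f$ if necessary, we can arrange that $\tau\ge0$.

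### 2.2 Polyhedra and the Decision Problem

**Problem 2.2 (Constrained Quadratic Equation).** Given $f\in\mathbb Z[x_1,\dots,x_n]$ of degree at most two, an integer matrix $A$ and an integer vector $b$, all in binary, decide whether some $x\in\mathbb Z^n$ satisfies $f(x)=0$ and $Ax\le b$.

An object is *small* if its bit-size is bounded by a fixed polynomial in the bit-size of the data under discussion. Our arguments compose such bounds a constant number of times. The one exception, Lemma 5.1, is estimated explicitly.

**Lemma 2.3.** If $x\in\mathbb Z^n$ and $Ax\le b$, then $x=v_0+\sum_{j=1}^m\lambda_jv_j$, where $m\le n$, the $\lambda_j$ are natural numbers, and the $v_j$ are small integer vectors with $Av_0\le b$ and $Av_j\le0$ for $j\ge1$.

*Proof.* The polyhedron is the sum of a polytope with small vertices and a cone with small integer generators [18, Theorem 10.2]. By Carathéodory's theorem, $x=q+\sum_{j\le m}\mu_jv_j$, with $q$ in the polytope, $\mu_j\ge0$, and $m\le n$ generators $v_j$. Take $\lambda_j=\lfloor\mu_j\rfloor$ and $v_0=x-\sum\lambda_jv_j$. ∎

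In particular, a linear system with an integer solution has a small one.

**Theorem 2.4 (Frank–Wolfe [7], Vavasis [21]).** A rational quadratic polynomial that is bounded below on a non-empty rational polyhedron attains its minimum there at a small rational point.

Applying this on the standard simplex, we see that $v_+$ and $v_-$ in Definition 2.1 can be chosen small.

## 3 Solving Quadratic Equations over the Integers

The loops of Section 4 need an integer zero as their initial state. When $Q$ is Lorentzian, we must also control the side on which that zero lies.

### 3.1 Equations in Two and Three Variables

We use two published results.

**Theorem 3.1 (Lagarias [14]).** Solvability in $\mathbb N^2$ of a quadratic equation in two unknowns is in NP.

**Theorem 3.2 (Dietmann [6]).** If a quadratic polynomial in three variables with $\delta\ne0$ has an integer zero, then it has one whose entries are bounded by a fixed polynomial in the largest absolute value of its coefficients.

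Theorem 3.2 says nothing about sides, and the side matters.

**Example 3.3.** The equation $(4x_1+3)(4x_2+3)=4x_3^2+1$ has the integer solution $(-1,-1,0)$. It also has real solutions with all entries arbitrarily large. Yet it has no natural solution, since $4x_3^2+1$ has no positive divisor congruent to $3$ modulo $4$.

The next lemma shows that, in three variables, a congruence determines the side.

**Lemma 3.4.** Let $Q$ be a Lorentzian form in three variables. Let $y,y'\in\mathbb Z^3$ satisfy $Q(y)=Q(y')=\tau>0$ and $y\equiv y'\pmod{8\tau^2\delta}$. Then $y$ and $y'$ lie on the same side.

*Proof.* The signature gives $\delta>0$. By the congruence, $B(y,y')=\tau(2\theta-1)$ for an integer $\theta\equiv1\pmod{4\tau\delta}$. It suffices to show that $\theta>0$. The integer vector $e=y'-(2\theta-1)y$ satisfies
$$B(e,y)=0,\qquad Q(e)=4\tau\theta(1-\theta).$$

Let $p$ be a prime dividing $\theta$, so that $p\nmid 2\tau\delta(1-\theta)$. The orthogonal complement of $y$ in $\mathbb Z_p^3$ is a unimodular binary lattice, with determinant $\tau\delta$ up to squares. If $-\tau\delta$ is a non-residue modulo $p$, this lattice is anisotropic modulo $p$, and its non-zero values have even valuation. In that case $p$ divides $\theta$ to an even power. Hence the Jacobi symbol $\left(\frac{-\tau\delta}{|\theta|}\right)$ equals $1$.

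If $\theta$ were negative, then $|\theta|\equiv-1\pmod{4\tau\delta}$, and quadratic reciprocity would give the value $-1$. ∎

**Proposition 3.5.** Let $n=3$, $\delta\ne0$ and $\tau>0$, and let $x$ be an integer zero of $f$. Then $f$ has a small integer zero $x'$ such that, if $Q$ is Lorentzian, $Dx'+h$ and $Dx+h$ lie on the same side.

*Proof.* Let $M=8\tau^2|\delta|$, and let $r$ be the reduction of $x$ modulo $M$. Theorem 3.2, applied to $z\mapsto f(r+Mz)$, gives a small zero $x'\equiv x\pmod M$ of $f$. Now use Lemma 3.4. ∎

### 3.2 Equations in Four or More Variables

For a quadratic space $V$, let $O'(V)$ be the group of rotations with trivial spinor norm.

**Theorem 3.6 (Strong approximation [17, 104:4]).** Let $V=\mathbb Q^n$ carry a non-singular indefinite form, with $n\ge3$. Let $T$ be a finite set of primes, and let $\varphi_p\in O'(V\otimes\mathbb Q_p)$ for $p\in T$. Then there is $\sigma\in O'(V)$ that is as close as desired to every $\varphi_p$ and is $p$-integral for every $p\notin T$.

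**Proposition 3.7.** Let $n\ge4$, $\delta\neq0$ and $\tau>0$, and let $Q$ be indefinite. If $f$ has a zero modulo $2\tau$, then it has an integer zero $x$. If $Q$ is Lorentzian, the side of $Dx+h$ can be prescribed.

*Proof.* We first find $y_p\in\mathbb Z_p^n$ with $Q(y_p)=\tau$ for every prime $p$.

Let $f(r)\equiv0\pmod{2\tau}$. Since $D$ is even, (1) gives $Q(Dr+h)=\tau\rho$ with $\rho\equiv1\pmod{4D}$. For $p\mid D$, the number $\rho$ has a square root $s\equiv1\pmod D$ in $\mathbb Z_p$. Take $y_p=(Dr+h)/s$, which is congruent to $h$ modulo $D$. For $p\nmid D$, the form is unimodular of rank at least three over $\mathbb Z_p$, with $p$ odd. It therefore splits off a hyperbolic plane and represents $\tau$.

By the Hasse–Minkowski theorem, $Q(y_0)=\tau$ for some $y_0\in\mathbb Q^n$. In the Lorentzian case, change the sign of $y_0$ if necessary so that it lies on the prescribed side. Let $T$ consist of the primes dividing $D$ or a denominator of $y_0$.

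For $p\in T$, Witt's theorem gives an isometry over $\mathbb Q_p$ taking $y_0$ to $y_p$. The complement of $y_0$ has dimension at least three. It therefore has reflections, and rotations of every spinor norm [17, 91:6]. Composing with these, we obtain $\varphi_p\in O'(V\otimes\mathbb Q_p)$ with $\varphi_py_0=y_p$.

Theorem 3.6 now gives $\sigma\in O'(V)$ such that $y=\sigma y_0$ is integral and $y\equiv h\pmod D$. By (1), this yields an integer zero of $f$.

Finally, $\sigma$ is a product of an even number of reflections in vectors $v_i$ with $\prod Q(v_i)>0$. So an even number of the $v_i$ have $Q(v_i)>0$. In the Lorentzian case, exactly these reflections exchange the two sides. Hence $y$ and $y_0$ lie on the same side. ∎

## 4 Forms That Change Sign: Pell Loops

The main result of this section turns an integer zero into a natural one. For a zero $x$ of $f$, let $g_x(e)=2B(x,e)+L(e)$. Then $f(x+e)=g_x(e)+Q(e)$.

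**Theorem 4.1 (Pell Loops).** Let $Q$ be irreducible, and let $x$ be an integer zero of $f$. Suppose that $u,u'\in\mathbb R^n$ satisfy
$$Q(u)=Q(u')=0,\qquad u>0,\qquad B(u,u')>0,\qquad g_x(u')>0. \tag{2}$$
Then $f$ has infinitely many zeros in $\mathbb N^n$.

We first choose a rational plane, and then build a loop on it.

### 4.1 Constructing the Loop

Put $\Delta(a,b)=B(a,b)^2-Q(a)Q(b)$.

**Lemma 4.2.** In Theorem 4.1, we may assume that $u$ and $u'$ span the same real plane as two integer vectors $a,b$ for which $\Delta(a,b)$ is positive and not a square.

*Proof.* Diagonalise $Q$ over $\mathbb Q$. If the rank is two, with coefficients $c_1,c_2$, then $-c_1c_2$ is not a square, by irreducibility. If the rank is larger, take three non-zero coefficients. The three numbers $-c_ic_j$ have a negative product, so one of them is not a square.

In either case, some rational vectors $a_0,b_0$ have a non-square $\Delta(a_0,b_0)$. This number is then a non-square in $\mathbb Q_p$ for some prime $p$.

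Choose rational vectors $(a,b)$ close to $(u,u')$ over $\mathbb R$ and close to $(a_0,b_0)$ over $\mathbb Q_p$. Then $\Delta(a,b)$ is positive and not a square. The real plane spanned by $a$ and $b$ contains isotropic vectors close to $u$ and $u'$, because simple roots of a binary form vary continuously. These vectors still satisfy the strict inequalities in (2). Finally, clear the denominators of $a$ and $b$. ∎

*Proof of Theorem 4.1.* Let $E$ be the plane from Lemma 4.2, and let $\Delta=\Delta(a,b)$. Define $J\colon E\to E$ by
$$Je=B(e,b)\,a-B(e,a)\,b.$$
This map preserves the lattice $\mathbb Za+\mathbb Zb$. Direct calculation gives $B(Je,e)=0$ and $J^2=\Delta I$, and hence $Q(Je)=-\Delta Q(e)$.

Take positive integers $s,t$ with $s^2-\Delta t^2=1$. Then $R=sI+tJ$ preserves both $Q$ and the lattice. Its eigenvalues are $\lambda$ and $\lambda^{-1}$, where $\lambda=s+t\sqrt\Delta>1$. Its eigenvectors are therefore isotropic. After inverting $R$ if necessary, we have $Ru=\lambda u$ and $Ru'=\lambda^{-1}u'$.

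Since $Q$ is non-singular on $E$, there is a rational $q\in E$ with $g_x=2B(q,\cdot)$ on $E$. Consequently,
$$f(x+e)=Q(q+e)-Q(q)\qquad(e\in E).$$
Some positive power of $R$ is the identity modulo the denominators of $q$ in the basis $a,b$. Replace $R$ and $\lambda$ by that power, and consider the affine loop
$$z\leftarrow x;\quad\textbf{while}\ \star\ \textbf{do}\ \ z\leftarrow x-q+R(z-x+q).$$
Its states $z_k=x+(R^k-I)q$ are integer zeros of $f$.

Write $q=\mu u+\mu'u'$. Then $2\mu B(u,u')=g_x(u')$, so $\mu>0$. Thus
$$z_k=x+\mu(\lambda^k-1)u+\mu'(\lambda^{-k}-1)u',$$
and every entry of $z_k$ tends to $+\infty$. ∎

**Example 4.3.** Let $f=x_1^2-x_2^2+x_3^2+6x_1+5$, with the zero $x=(-1,0,0)$. Take $a=(1,0,1)$ and $b=(0,1,0)$. Then $\Delta=2$, $q=a$, and $u,u'=a\pm\sqrt2\,b$. In the basis $a,b$ we can use $R=\left(\begin{smallmatrix}3&2\\4&3\end{smallmatrix}\right)$. The loop continues through the natural zeros $(1,4,2)$ and $(15,24,16)$.

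### 4.2 Finding the Directions

Throughout this subsection, $n\ge3$ and $v_+,v_-\in\mathbb N^n$ satisfy $Q(v_+)>0>Q(v_-)$.

Perturb $v_+$ and $v_-$ slightly so that all their entries are positive. The segment between them contains exactly one zero $u>0$ of $Q$. This zero is simple, so $A_Qu\neq0$. If $Q$ is Lorentzian, $u$ lies in the closure of the side of $v_+$.

Choose $e$ with $B(u,e)=1$, and put $u_0=e-\frac12Q(e)u$. Then $Q(u_0)=0$ and $B(u,u_0)=1$.

**Proposition 4.4.** Let $Q$ be irreducible, and suppose that $L(w)\ne0$ for some $w\in\operatorname{rad}Q$. If $f$ has an integer zero, then it has a zero in $\mathbb N^n$.

*Proof.* Let $x$ be an integer zero. Since $g_x(w)=L(w)\ne0$, the vector $u'=u_0+\lambda w$ satisfies (2) for a suitable real $\lambda$. ∎

**Proposition 4.5.** Let $\delta\ne0$ and $\tau>0$, and let $x$ be an integer zero of $f$. If $Q$ is Lorentzian, assume that $y=Dx+h$ lies on the side of $v_+$. Then $f$ has a zero in $\mathbb N^n$.

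*Proof.* The form has rank at least three, so it is irreducible. Since $g_x=\frac2DB(y,\cdot)$, we need an isotropic $u'$ with $B(u,u')>0$ and $B(y,u')>0$.

If $B(y,u)>0$, take
$$u'=y-\frac{\tau}{2B(y,u)}\,u .$$
Then $Q(u')=0$, $B(u,u')=B(y,u)$ and $B(y,u')=\tau/2$. This covers the Lorentzian case.

Otherwise $Q$ has at least two positive eigenvalues. Let $W$ be the orthogonal complement of $u$ and $u_0$. For $\omega\in W$, the vector $u'=u_0+\omega-\frac12Q(\omega)u$ is isotropic and has $B(u,u')=1$. Moreover,
$$B(y,u')=B(y,u_0)+B(y,\omega)-\tfrac12B(y,u)Q(\omega).$$
If $B(y,u)<0$, let $\omega$ be a large multiple of a vector of $W$ on which $Q$ is positive. If $B(y,u)=0$, then $y\in\mathbb Ru+\omega_0$ for some $\omega_0\in W$ with $Q(\omega_0)=\tau$, and we let $\omega$ be a large positive multiple of $\omega_0$. In both cases $B(y,u')>0$. ∎

When $\tau=0$, scaling takes the place of the loop. We use weak approximation for isotropic vectors [3, Chapter 6, §9]: if a non-singular form in at least three variables is isotropic over $\mathbb Q$, then its zeros at finitely many places can be approximated simultaneously by a rational zero.

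**Proposition 4.6.** Let $\delta\ne0$ and $\tau=0$. Suppose that $y^*\in\mathbb Z^n$ and $k\in\mathbb Z$ satisfy
$$\gcd(y_1^*,\dots,y_n^*,D)=1,\qquad Q(y^*)\equiv0\pmod{D^3},\qquad ky^*\equiv h\pmod D. \tag{3}$$
Then $f$ has a zero in $\mathbb N^n$.

*Proof.* Let $p^m$ be the exact power of a prime $p\mid D$ that divides $D$. We have $\operatorname{adj}(A_Q)\cdot2A_Qy^*=2\delta y^*$, so some partial derivative of $Q$ at $y^*$ has valuation at most $m$. Hensel's lemma gives a zero $y_p\equiv y^*\pmod{p^m}$ of $Q$ over $\mathbb Z_p$, and $y_p\neq0$.

The form is also isotropic over $\mathbb R$ and at the primes not dividing $D$. By Hasse–Minkowski, it is isotropic over $\mathbb Q$.

Approximate $u$ and the $y_p$ by a rational zero $y^\circ$ of $Q$. We obtain $y^\circ>0$, with denominator prime to $D$ and $y^\circ\equiv y^*\pmod D$. Let $j$ be a large positive multiple of that denominator with $j\equiv k\pmod D$. Then $(jy^\circ-h)/D$ is a zero of $f$ in $\mathbb N^n$. ∎

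## 5 Arbitrary Quadratic Equations: Certificates

By Lemma 2.3, it suffices to consider zeros in $\mathbb N^n$. We first fix the coordinates in which a zero can be close to the boundary. Afterwards, either a small zero exists or Section 4 applies.

### 5.1 Deep Equations

Let $f_0$ be the given polynomial, in $m$ variables. Substituting values for some variables replaces its quadratic part by a principal subform $Q$. For any resulting polynomial $f=Q+L+c$, put
$$H=H(f)=\max\bigl(1,\|L\|,\sqrt{|c|}\bigr).$$

There is a small integer $K\ge4$, depending only on the quadratic part of $f_0$, such that all these polynomials have the following properties.

- **(K1)** The absolute values of the entries of $A_Q$ sum to at most $K$. If $\operatorname{rad}Q$ is a line, it is spanned by an integer vector $w$ with $\sum|w_i|\le K$.
- **(K2)** If $\operatorname{rad}Q\cap\ker L\ne0$, this space contains a non-zero integer vector of norm at most $KH$.
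- **(K3)** Every linear form $L'$ vanishing on $\operatorname{rad}Q$ equals $-2B(z,\cdot)$ for some $z$ with $\|z\|\le K\|L'\|$.
- **(K4)** If $Q(y)\ne0$ for all real $y>0$, then $|Q(y)|\ge(\min_iy_i)^2/K$ for all real $y>0$.

The first three follow from Cramer's rule. For (K2), note that each minor involves the row $L$ at most once. For (K4), the form has constant sign on $\{y>0\}$. Apply Theorem 2.4 to $\pm Q$ on $\{y:y_i\ge1\text{ for all }i\}$, and use homogeneity.

Call $f$ *deep* if it has a zero in $\mathbb N^n$ and all entries of all such zeros exceed $K^5H$.

**Lemma 5.1.** Suppose that $f_0$ has a zero in $\mathbb N^m$. By substituting small natural numbers for some variables, we obtain a small polynomial $f$ that has a natural zero and either has at most two variables or is deep.

*Proof.* While at least three variables remain and some natural zero has an entry $x_i\le K^5H$, substitute that entry. By (K1), the new linear part has norm at most $(1+2K^6)H$. The new constant has absolute value at most $(1+K^5+K^{11})H^2$. So $H$ grows by a factor of at most $K^7$ in each step, and stays below $K^{7m}H(f_0)$. ∎

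It is essential here that the threshold is linear in $H$, since the substitution is repeated up to $m$ times.

**Lemma 5.2.** If $f$ is deep, then either $\delta\ne0$, or $\operatorname{rad}Q$ is a line spanned by a vector $w$ with $L(w)\ne0$.

*Proof.* Otherwise (K2) gives an integer vector $d\ne0$ with $\|d\|\le KH$ such that $f$ is invariant under translation by $d$. We may assume that $d$ has a negative entry. Take a natural zero $x$ and the largest integer $j$ with $x+jd\ge0$. Then $x+jd$ is a natural zero with an entry below $KH$, a contradiction. ∎

### 5.2 Equations with Small Solutions

**Lemma 5.3.** Let $w\in\mathbb N^n\cap\operatorname{rad}Q$ be small, with $L(w)<0$. Suppose that $Q$ takes a positive value on $\mathbb N^n$. If $f$ has an integer zero, then it has a small zero in $\mathbb N^n$.

*Proof.* Put $M=-L(w)$, and choose a small $v\in\mathbb N^n$ with $Q(v)>0$. Let $r\ge0$ be the reduction of an integer zero modulo $M$. For some small $j\in\mathbb N$, the vector $r'=r+jMv$ satisfies $f(r')\ge0$. Also $M\mid f(r')$. Hence $r'+(f(r')/M)\,w$ is a small natural zero. ∎

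**Proposition 5.4.** Let $f$ be deep, with $n\ge3$. If $Q$ does not change sign, then $f$ has a small zero in $\mathbb N^n$.

*Proof.* Replacing $f$ by $-f$ if necessary, assume that $Q\ge0$ on the non-negative orthant. By Lemma 5.2, $Q$ is non-zero, so it takes a positive value on $\mathbb N^n$. By Lemma 5.3, we may assume that no $w\ge0$ in $\operatorname{rad}Q$ has $L(w)<0$.

If $\delta\ne0$, put $L_+=0$. Otherwise, take $w$ as in (K1). By our assumption, some index $i$ has $w_iL(w)>0$, and we put $L_+(x)=(L(w)/w_i)\,x_i$.

In both cases, $L-L_+$ vanishes on $\operatorname{rad}Q$ and has norm at most $2KH$. By (K3),
$$f(x)=Q(x-z)+L_+(x)-t,\qquad \|z\|\le2K^2H,\qquad |t|=|Q(z)-c|\le5K^5H^2.$$
Let $x$ be a natural zero. Then $L_+(x)\ge0$, and all entries of $x-z$ exceed $K^5H/2$.

If $Q$ were positive at all $y>0$, then (K4) would give $Q(x-z)\ge K^9H^2/4>t$, which is impossible. So $Q(u)=0$ for some $u>0$. This point is a local minimum of $Q$. Hence $u\in\operatorname{rad}Q$, and $Q$ is positive semidefinite. In particular, $\delta=0$.

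Both $Q(x-z)$ and $L_+(x)$ now lie in $[0,t]$. Semidefiniteness gives $\|A_Q(x-z)\|^2\le Kt$. So the integer vector $A_Qx$ and the entry $x_i$ are small. They determine $x$, because $w_i\ne0$. Thus $x$ is small. ∎

**Proposition 5.5.** Let $f$ be deep, with $n\ge3$. If $Q$ changes sign and is reducible, then $f$ has a small zero in $\mathbb N^n$.

*Proof.* By Gauss's lemma, $Q=\ell_1\ell_2$ for small integer linear forms $\ell_1,\ell_2$. By Lemma 5.2, we have $n=3$, and $\operatorname{rad}Q$ is spanned by a small integer vector $w$ with $L(w)\neq0$. If $w\ge0$ or $-w\ge0$, apply Lemma 5.3 to $f$ or $-f$.

Otherwise $w$ has entries of both signs. Let $x$ be a natural zero, and number the factors so that $|\ell_1(x)|\le|\ell_2(x)|$. Write $x=e+\lambda w$, where $e$ is a linear function of $\ell_1(x)$ and $\ell_2(x)$ with small coefficients. The condition $x\ge0$, read at a positive and at a negative entry of $w$, gives $|\lambda|\le\|e\|$.

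Hence $\|x\|\le K'|\ell_2(x)|$ for a small $K'$. As $x\ne0$, we have $|\ell_2(x)|\ge1$, and
$$|\ell_1(x)\ell_2(x)|=|L(x)+c|\le\bigl(3K'\|L\|+|c|\bigr)\,|\ell_2(x)|.$$
So $k=\ell_1(x)$ is small. The linear system
$$x'\ge0,\qquad \ell_1(x')=k,\qquad k\,\ell_2(x')+L(x')+c=0$$
has the integer solution $x$. It therefore has a small integer solution, which is a zero of $f$. ∎

### 5.3 The Procedure: Certifying a Constrained Quadratic Equation

**Algorithm 1** (non-deterministic; all guesses are small).

1. Guess integer vectors $v_0,\dots,v_m$ with $m\le n$, $Av_0\le b$ and $Av_j\le0$ for $j\geq1$. Let $f_0(\lambda)=2f(v_0+\sum\lambda_jv_j)$.
2. Guess natural values for some variables of $f_0$, and guess a sign. From now on, $f$ denotes the resulting polynomial multiplied by that sign, and $n$ is its number of variables.
3. If $n\le2$, run the procedure of Theorem 3.1 and return its answer.
4. Either guess a zero of $f$ in $\mathbb N^n$ and accept, or continue.
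5. Check that $Q$ is irreducible. Guess $v_\pm\in\mathbb N^n$ with $Q(v_+)>0>Q(v_-)$. Accept on guessing one of the following:
   - **(a)** an integer zero of $f$, and a vector $w\in\operatorname{rad}Q$ with $L(w)\neq0$;
   - **(b)** for $\delta\ne0$ and $\tau=0$, a solution of (3);
   - **(c)** for $\delta\ne0$, $\tau>0$ and $n=3$, an integer zero $x$, with $B(Dx+h,v_+)>0$ if $Q$ is Lorentzian;
   - **(d)** for $\delta\ne0$, $\tau>0$ and $n\ge4$, a zero of $f$ modulo $2\tau$.

**Theorem 5.6.** Problem 2.2 is NP-complete. In particular, solvability of a quadratic equation over $\mathbb N$ is NP-complete.

*Proof.* Hardness is due to Manders and Adleman [15]. We show that Algorithm 1 is a correct NP procedure.

*Running time.* Rational diagonalisation gives the rank and signature of $Q$ in polynomial time. Irreducibility then needs at most one test for a rational square. The other checks are direct.

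*Soundness.* A natural zero of the reduced polynomial yields a solution of the input. Such a zero exists in case (a) by Proposition 4.4, in case (b) by Proposition 4.6, and in case (c) by Proposition 4.5. In case (d), combine Propositions 3.7 and 4.5.

*Completeness.* Suppose the input is solvable. By Lemmas 2.3 and 5.1, Steps 1 and 2 can reach a solvable $f$ that has at most two variables or is deep. In the first case, Step 3 accepts. So let $f$ be deep, with $n\ge3$, and let $x$ be a natural zero.

By Propositions 5.4 and 5.5, Step 4 can accept unless $Q$ is irreducible and changes sign. Assume that it has both properties. Small vectors $v_\pm$ then exist.

If $\delta=0$, take a small integer $w$ as in Lemma 5.2, and let $r$ be the reduction of $x$ modulo $|L(w)|$. Then $r-(f(r)/L(w))\,w$ is a small integer zero, which gives (a).

Now let $\delta\ne0$, and choose the sign in Step 2 so that $\tau\ge0$. By (K3), $\|h\|\le DKH$. Since $f$ is deep, $y=Dx+h>0$.

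- If $\tau=0$, write $y=ky^*$ with $y^*$ primitive. Reducing $k$ modulo $D$ and $y^*$ modulo $D^3$ gives (b).
- If $\tau>0$ and $n\ge4$, reducing $x$ modulo $2\tau$ gives (d).
- If $\tau>0$ and $n=3$, Proposition 3.5 supplies a small zero. This gives (c), provided that in the Lorentzian case we can choose $v_+$ on the side of $y$.

For that last choice, take a small vector $a$ with $Q(a)>0$, signed so that $B(a,y)>0$. The polytope
$$\Bigl\{v\ge0:\ \sum_iv_i=1,\ B(a,v)\ge0\Bigr\}$$
contains a positive multiple of $y$, so the maximum of $Q$ on it is positive. By Theorem 2.4, the maximum is attained at a small point. That point lies on the side of $a$, which is the side of $y$. Clearing denominators gives $v_+$. ∎

## 6 Cubic Equations: Large Solutions

The cubic analogue of Pell's equation has an additional feature: its left-hand side is non-negative on $\mathbb N^3$. A single cubic equation can therefore impose many such equations at once. Put $\operatorname{tow}(1)=2$ and $\operatorname{tow}(k+1)=2^{\operatorname{tow}(k)}$.

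**Theorem 6.1.** For every $k\ge1$ there is a cubic equation in $9k$ unknowns, of size polynomial in $k$, that is solvable over $\mathbb N$ and in which every natural solution has an entry of at least $\operatorname{tow}(k)$.

*Proof.* For $m\in\{2,3\}$, the norm of $x+y\sqrt[3]m+z\sqrt[3]{m^2}$ is
$$N_m(x,y,z)=x^3+my^3+m^2z^3-3mxyz.$$
By the inequality of arithmetic and geometric means, $N_m\ge0$ on $\mathbb N^3$. A non-zero element has non-zero norm, so $N_m(1+x,y,z)-1\ge0$ on $\mathbb N^3$.

The units of norm $1$ in $\mathbb Z[\sqrt[3]m]$ form an infinite cyclic group. Let $\alpha>1$ and $\beta>1$ generate it for $m=2$ and $m=3$, respectively. They are multiplicatively independent, since the two cubic fields meet in $\mathbb Q$.

The complex conjugates of $\alpha^a$ have modulus $\alpha^{-a/2}$. So for $a\ge0$, the first coordinate $U$ of $\alpha^a$ satisfies $|3U-\alpha^a|\le2$. For large $a$, all three coordinates are positive. The same holds for $\beta$.

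*The equation.* Take $k$ triples of unknowns for each $m$. Add up the $2k$ polynomials $N_m(1+x,y,z)-1$. Write $U_i$ and $V_i$ for the first coordinates $1+x$ of the triples for $m=2$ and $m=3$. For a large absolute constant $C$, impose
$$U_1\ge C,\qquad U_{i+1}\ge2U_i\ \ (i<k),\qquad C\,|U_i-V_i|\le U_1\ \ (i\le k). \tag{4}$$
These are $3k$ linear inequalities. Turn each into an equation with a slack variable, and add its square to the sum.

All summands are non-negative. The sum therefore vanishes exactly when (4) holds with the correct slacks and the triples represent units $\alpha^{a_i}$ and $\beta^{b_i}$. Put
$$\Lambda_i=a_i\log\alpha-b_i\log\beta,\qquad \rho_i=C\alpha^{a_i-a_1}.$$

*Every solution is large.* For large $C$, (4) implies that the $a_i$ increase strictly and that
$$|\alpha^{a_i}-\beta^{b_i}|\le7U_1/C\le3\alpha^{a_1}/C.$$
Hence $|\Lambda_i|\le6/\rho_i$, and $|\Lambda_{i+1}-\Lambda_i|\le12/\rho_i$.

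By Baker's theorem [1, Theorem 3.1], there is a constant $\kappa\ge1$ such that
$$|g\log\alpha-g'\log\beta|\ge(2g)^{-\kappa}$$
for all integers $g\ge1$ and $g'$. With $g=a_{i+1}-a_i$, this gives $2g\ge(\rho_i/12)^{1/\kappa}$. Also $\rho_{i+1}\ge\alpha^g$.

So the numbers $r_i=\rho_i^{1/(2\kappa)}$ satisfy $\log r_{i+1}\ge c_0r_i^2$ for an absolute constant $c_0>0$. For large $C$, it follows that $r_1\ge3$ and $r_{i+1}\ge2^{r_i}$. Finally, $U_k\ge\rho_k/2\ge r_k+1$, so the unknown $U_k-1$ is at least $\operatorname{tow}(k)$.

*A solution exists.* By Dirichlet's approximation theorem, $|g\log\alpha-g'\log\beta|$ is arbitrarily small for suitable arbitrarily large positive integers $g,g'$.

Start with $\rho_1=C$. For $i=1,\dots,k-1$, choose $g_i,g_i'$ with
$$\alpha^{g_i}\ge4,\qquad |g_i\log\alpha-g_i'\log\beta|\le\frac1{20\rho_i},$$
and put $\rho_{i+1}=\rho_i\alpha^{g_i}$. Then choose very large $a_k,b_k$ with $|\Lambda_k|\le1/(20\rho_k)$. Set $a_i=a_{i+1}-g_i$ and $b_i=b_{i+1}-g_i'$.

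Summing a geometric series gives $|\Lambda_i|\le1/(10\rho_i)$. Hence $|\alpha^{a_i}-\beta^{b_i}|\le\alpha^{a_1}/(5C)$. When $a_k$ and $b_k$ are large enough, all coordinates are positive and (4) holds. ∎

## 7 Conclusion

### 7.1 Related Work

**Quadratic Equations.** Decision procedures over $\mathbb Z$ are due to Siegel [19] and to Grunewald and Segal [8]. The closest earlier result is the procedure over $\mathbb N$ in [9]. It relies on arithmetic orthogonal groups, and the general plan of moving an integer solution into the feasible region by automorphs goes back to that work. Theorem 5.6 strengthens its conclusion from decidability to membership in NP.

Kornhauser [13] and Dietmann [6] prove polynomial search bounds for non-singular equations in at least five and at least three variables, respectively. Those bounds concern unrestricted integer solutions. They cannot hold under linear constraints, which can confine the solutions to a Pell conic.

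Proposition 3.7 is a classical consequence of strong approximation. Lemma 3.4 is an explicit instance of the spinor-norm, or Brauer–Manin, obstruction [4].

**Integer Quadratic Programming.** Del Pia, Dey and Molinaro [5] show that feasibility with one quadratic *inequality* is in NP, even with additional real variables, by exhibiting small solutions. Equations do not always have small solutions. For integer variables, Theorem 5.6 also covers their case, through a slack variable.

**Loops and Higher Degree.** The matrix $R$ of Section 4 is the integral counterpart of the update matrix in [10]. That paper works over $\mathbb Q$ and has no inequality constraints.

Non-negative cubics such as $N_2$ were used in [2] to force irrational solutions. Linear inequalities between powers of two bases are studied, also by means of Baker's theorem, in [11]. In degree four, Sun [20] has recently shown that 47 natural unknowns suffice for undecidability.

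### 7.2 Discussion

**One quadratic atom.** Satisfiability of existential Presburger formulas with one additional quadratic equation or inequality is NP-complete. Guess the truth values of the atoms and a sign for each disequality. Then express congruences, and any quadratic inequality, with extra variables. The result is an instance of Problem 2.2.

**Heisenberg groups.** The knapsack problem asks whether $g_1^{x_1}\cdots g_r^{x_r}=g$ has a solution in $\mathbb N^r$. In an integer Heisenberg group, this amounts to linear equations and one quadratic equation, which is how decidability was proved in [12]. By Theorem 5.6, the problem is in NP for matrix entries given in binary. It is NP-hard already in the centre of the group.

**Search bounds.** Our certificates avoid any estimate for the solution that they certify. We have not proved a general bound on the least natural solution of a quadratic equation.

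**Degree three.** Theorem 6.1 rules out deciding cubic equations over $\mathbb N$ by a search up to an elementary bound. It is not a complexity lower bound, and the decidability of cubic equations remains open.
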